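\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cx}{\C^\times}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sD}{\mathscr{D}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
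\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\title{2d mirrors of spherical Fano manifolds and their branes in the Coulomb branch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an equivariant Landau--Ginzburg mirror for every smooth spherical Fano variety and prove a mirror theorem for it. The mirror is obtained from Rietsch's mirror of one flag variety by adding explicit monomials indexed by the Borel-stable divisors. Its periods are the quantum period and all of its Seidel twists, and its volume form satisfies the equivariant quantum differential and difference equations. Its critical locus lifts to the Coulomb branch, where it is dense in a component of Teleman's Lagrangian. As an application, we show that the equivariant quantum cohomology of the wonderful compactification of an adjoint group $H$ is the coordinate ring of the pure-gauge Coulomb branch of $H$.
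\end{abstract}
\maketitle

\section{Introduction}
This paper constructs 2d mirrors for all spherical Fano manifolds and identifies the branes that they define in the Coulomb branch.

Let a reductive group $G$ act on a smooth projective variety $Y$. In Teleman's picture \cite{Te}, $Y$ determines a Lagrangian in the pure-gauge Coulomb branch $C_G$, and there are two ways to look for it. The first takes the support of the equivariant quantum cohomology $QH_G(Y)$ \cite{GMP,CCL}. The second, due to Chan and Leung \cite{CL}, starts from a Landau--Ginzburg mirror $(Y^\vee,f)$ with a map $\tau:Y^\vee\to\check T$ to the dual torus. They conjecture that the equivariant critical locus lifts to $C_G$ through a transverse Hilbert scheme. The agreement of the two constructions is conjectured in \cite{CCL}.

The second construction needs an equivariant mirror as input. The basic known cases are toric manifolds \cite{Gi98} and flag varieties \cite{Ri,LT,Ch1}. Both are \emph{spherical}, meaning that a Borel subgroup has a dense orbit. Spherical manifolds are the nonabelian counterpart of toric manifolds, and they include complete quadrics and all smooth equivariant compactifications of symmetric spaces and reductive groups. To our knowledge, their quantum cohomology has been accessible only in special families, such as toric bundles over flag varieties \cite{Bro} and horospherical varieties of Picard rank one \cite{GPPS}. (See \cite{LRY} for an extension of Rietsch's theory in a different direction, to Schubert varieties.) We treat all spherical Fano manifolds at once, without using their classification.

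\subsection*{Mirror construction}
Let $Y$ be a spherical Fano manifold and $\Delta$ its finite set of $B$-stable prime divisors. Let $\omega_D$ be the $B$-weight of the section cutting out $D\in\Delta$. The divisors that are not $G$-stable are called colors. They come in three types $a$, $2a$ and $b$, recalled in Section~\ref{sec:spherical}. Put
\[
c_D=\begin{cases}
1& \text{if $D$ is $G$-stable or of type $a$,}\\
2& \text{if $D$ is of type $2a$,}\\
0& \text{if $D$ is of type $b$.}
\end{cases}
\]
Let $P$ be the stabilizer of the dense $B$-orbit, and let $F=G/P^-$. We use the K\"ahler tori $\cK_Y=\Pic Y\otimes\Cx$ and $\cK_F=X^*(P)\otimes\Cx$. A point $y\in(\Cx)^\Delta$ determines
\[
q(y)=\prod_D [D]\otimes y_D\in\cK_Y,\qquad q_F(y)=\prod_D\omega_D\otimes y_D\in\cK_F .
\]
Let $(F^\vee\to\cK_F,f_F,\tau_F)$ be Rietsch's mirror of $F$. We define
\begin{equation}\label{eq:mirror}
Y^\vee=(\Cx)^\Delta\times_{\cK_F}F^\vee,\qquad f=f_F+\sum_{D\in\Delta}c_D\,y_D,\qquad \tau=\tau_F .
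\end{equation}
The fibres of $q:Y^\vee\to\cK_Y$ are smooth affine varieties of dimension $\dim Y$ with a volume form $\Omega$. Each contains a dense torus on which $f$ is a Laurent polynomial with positive coefficients. We write $\oint$ for the normalized integral over the corresponding compact torus.

\subsection*{The mirror theorem}
Each cocharacter $\lambda$ of $T$ gives a $Y$-bundle over $\PP^1$. Counting its sections through a given point defines a series $\Pi^\lambda_Y(q,z)$; see Definition~\ref{df:period}. For $\lambda=0$ this is the quantum period of $Y$.

\begin{thm}[=Theorem~\ref{thm:period}]\label{intro:period}
For every spherical Fano manifold $Y$ and every cocharacter $\lambda$,
\[
\Pi_Y^\lambda(q,z)=\oint e^{f/z}\,\tau^\lambda\,\Omega .
\]
\end{thm}

In particular, every spherical Fano manifold has a Laurent polynomial mirror in the sense of \cite{CCGGK}.

Having the identity for all $\lambda$ allows us to pass from periods to equations. Let $\sD$ be the algebra generated by the quantum connection, the shift operators, and the Novikov and equivariant parameters. It acts on the $T$-equivariant quantum cohomology $\cA_Y$ of $Y$ and on the equivariant Brieskorn lattice $\cB_Y$ of the mirror. Let
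\[
Z=\{(p,a)\in Y^\vee\times\lt:\ df+\langle a,d\log\tau\rangle=0\text{ at $p$ along the fibre of }q\}
\]
be the equivariant critical scheme, and let $\bK$ be the function field of $\cK_Y\times\lt$.

\begin{thm}[=Theorems~\ref{thm:brane} and \ref{thm:toroidal}]\label{intro:brane}
Let $Y$ be a spherical Fano manifold.
\begin{enumerate}
\item Every element of $\sD$ that annihilates $1\in\cA_Y$ annihilates $[\Omega]\in\cB_Y$.
\item The Weyl group $W$ acts on $Z$, and the transverse $W$-Hilbert scheme of $Z$ is $Z/W$, a smooth irreducible variety. The map $(\tau,a):Z\to T^*\check T$ induces a map $Z/W\to C_G$. The image of $Z/W$ in $\cK_Y\times C_G$ is dense in an irreducible component of the support of $QH_G(Y)$.
\item Suppose that $Y$ is toroidal and that every $T$-fixed point lies on a closed $G$-orbit. Then $1$ and $[\Omega]$ have the same annihilator in $\sD$, and $QH_T(Y)\otimes\bK\cong\C[Z]\otimes\bK$ as rings.
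\end{enumerate}
\end{thm}

Part (2) proves the nonabelianization conjecture of \cite{CL} for these mirrors, in the form where the critical scheme is used in place of its image in $T^*\check T$. Part (3) covers toric Fano manifolds, flag varieties and toroidal Fano compactifications of reductive groups. It does need a hypothesis, since the mirror can miss components of the support; see Example~\ref{ex:quadric}. We prove nothing here about spherical manifolds that are not Fano.

\subsection*{Wonderful compactifications}
Let $H$ be a semisimple group of adjoint type, and let $\overline H$ be its wonderful compactification, with boundary divisors $E_1,\dots,E_r$. The Coulomb branch $C_H$ carries the Toda fibration $\varpi$. It also carries functions $\vartheta_1,\dots,\vartheta_r$, the classes of the affine Schubert varieties attached to the fundamental coweights.

\begin{thm}[=Theorem~\ref{thm:wonderful}]\label{intro:wonderful}
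Let $b\in(\Cx)^r$, and let $\phi_b$ be the time-one Hamiltonian flow of $\sum_j b_j\vartheta_j$. This is an algebraic automorphism of $C_H$. At the K\"ahler parameter $q=\prod_j[E_j]\otimes b_j$, there is a ring isomorphism
\[
QH_{H\times H}(\overline H)\cong\C[C_H],\qquad [E_j]\longmapsto b_j\vartheta_j,
\]
under which the two sets of equivariant parameters become $\varpi$ and $\varpi\circ\phi_b$. In particular,
\[
\Spec QH(\overline H)=\varpi^{-1}(0)\cap\phi_b^{-1}\bigl(\varpi^{-1}(0)\bigr).
\]
\end{thm}

Thus the small quantum cohomology of $\overline H$ is the intersection of two Lagrangians in the Coulomb branch. This is a nonabelian version of Batyrev's presentation for toric Fano manifolds. A related link between loop groups and the Floer theory of group compactifications appears in \cite{EL}.

\subsection*{Degenerating spaces of sections}
The idea that a $G$-manifold should be expanded in terms of flag varieties is Teleman's \cite{Te}. We obtain such an expansion in Theorem~\ref{thm:reduction}, which expresses $\Pi^\lambda_Y$ through $\Pi_F^\lambda$. Following Givental \cite{Gi96} and Braverman \cite{Bra}, we view the coefficients of $\Pi_Y^\lambda$ as equivariant volumes of spaces of based quasi-sections. We then apply Popov's contraction \cite{Po} to the Cox ring of $Y$. This contraction has been used for toric degenerations in \cite{AB}, and for maps into spherical varieties in \cite{GN,SW}. The main new step is the computation of the limit cycle. Colors of type $b$ give strata of too small a dimension, and colors of type $2a$ give nonreduced components. This is the origin of the coefficients $c_D$.

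\section*{Notations}
The following notation is fixed throughout.
\begin{itemize}
\item $G$ is the product of a simply connected semisimple complex group and a torus; this can always be arranged by a finite cover. We fix $T\subset B\subset G$, with $\lt=\operatorname{Lie}T$, Weyl group $W$ and cocharacter lattice $\Lambda$.
\item $\check T=X^*(T)\otimes\Cx$ and $C_G=\Spec H_\bullet^G(\mathrm{Gr}_G)$, so that $C_T=\check T\times\lt$.
\item $Y$ is a smooth spherical Fano $G$-variety. We fix a splitting of $\Pic^GY\to\Pic Y$ and use it to linearize line bundles. The section $s_D$ of $\oh(D)$ cuts out $D\in\Delta$ and has $B$-weight $\omega_D$.
\item $o$ is the base point of $F=G/P^-$. For $\mu\in X^*(P)$, $L_\mu$ is the equivariant line bundle on $F$ with weight $\mu$ at $o$.
\item $\gamma_1,\dots,\gamma_n$ are the roots of the unipotent radical of $P$, and $2\rho_P$ is their sum. The sum of the positive coroots is $2\rho^\vee$.
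\item For $\chi\in\lt^*$ and $k\in\Z$, we put $[\chi]_k=\prod_{i\le0}(\chi+iz)\big/\prod_{i\le k}(\chi+iz)$.
\end{itemize}

\section{Spherical varieties and their contraction}\label{sec:spherical}
We need three standard facts, due to Brion and Luna; see \cite{Br89,Br97,Lu} and \cite[Sections~17 and 30]{Ti}. Let $\Xi\subset X^*(P)$ be the lattice of weights of $B$-eigenfunctions in $\C(Y)$, and let $r=\rk\Xi=\dim Y-\dim F$. The order of vanishing along $D$ defines $v_D\in\Xi^*$.

\begin{enumerate}
\item[(S1)] The sequence $0\to\Xi\xrightarrow{(v_D)}\Z^\Delta\to\Pic Y\to0$ is exact, and $\sum_Dv_D(\chi)\omega_D=\chi$. The weights $\omega_D$ are dominant, and their sum is ample on $F$. If $D$ is $G$-stable, then $v_D\ne0$.
\item[(S2)] Say that a simple root $\alpha$ \emph{moves} $D$ if $\langle\omega_D,\alpha^\vee\rangle\neq0$. If $\alpha$ moves some divisor, one of the following holds.
\begin{itemize}
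\item[($a$)] It moves two. Each has $\langle\omega_D,\alpha^\vee\rangle=1$, and $\alpha\in\Xi$ with $v_D(\alpha)=1$.
\item[($2a$)] It moves one, with $\langle\omega_D,\alpha^\vee\rangle=2$. Here $2\alpha\in\Xi$ and $v_D=\frac12\alpha^\vee|_\Xi$, and no other simple root moves $D$.
\item[($b$)] It moves one, with $\langle\omega_D,\alpha^\vee\rangle=1$ and $v_D=\alpha^\vee|_\Xi$.
\end{itemize}
All simple roots moving a given color have the same type, called the type of the color.
\item[(S3)] With its natural linearization, $-K_Y$ has a $B$-eigensection of weight $2\rho_P$ and divisor $\sum_Dm_DD$. Here $m_D\ge2$ if $D$ has type $b$, and $m_D=1$ otherwise.
\end{enumerate}
Note that $v_D\neq0$ whenever $m_D=1$.

Let $K$ be the torus with character lattice $\Pic Y$. The Cox ring of $Y$ is
\[
R=\bigoplus_{\cL\in\Pic Y}H^0(Y,\cL)=\bigoplus_{k\in\mathbb N^\Delta}V_k,
\]
where $V_k$ is the irreducible $G$-module generated by $\prod s_D^{k_D}$. Its highest weight is $\omega(k)=\sum k_D\omega_D$. The sections of any very ample bundle have the same nonvanishing locus $\hat Y\subset\Spec R$, which is a $K$-torsor over $Y$. Following \cite{Po}, consider
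\[
\fX=\Spec\bigoplus_{k}\ \bigoplus_{j\ge\langle\omega(k),2\rho^\vee\rangle}t^jV_k .
\]
It is a $G\times K$-variety, flat over the $t$-line $\A^1$, and $\fX_t=\Spec R$ for $t\ne0$.

Let $E$ be the total space of $\bigoplus_DL_{\omega_D}^{-1}$ over $F$. We write its points as $(u,(e_D))$.

\begin{lem}\label{lem:contraction}
The fibre $\fX_0$ is the affinization of $E$, and $\pi:E\to\fX_0$ is proper. Let $e\in E$.
\begin{enumerate}
\item If no $e_D$ vanishes, or only one does and that $D$ is $G$-stable or of type $a$, then $\pi$ is an isomorphism over a neighbourhood of $\pi(e)$.
\item If only one $e_D$ vanishes and $D$ has type $2a$, then over a neighbourhood of $\pi(e)$ the map $\pi$ is the product of a smooth variety with the minimal resolution of the cone $x_1^2=x_0x_2$.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $\C[\fX_0]$ is $\bigoplus V_k$ with the Cartan product. By the Borel--Weil theorem, this is $\C[E]$. The map $\pi$ is proper because the $L_{\omega_D}$ are globally generated.

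Let $F\to F'$ be the projection to the flag variety on which $\sum_{e_D\ne0}\omega_D$ is ample. The fibre of $\pi$ through $e$ is a fibre of $F\to F'$. In case (1), we have $F'=F$ by (S2), and the claim follows since $\fX_0$ is normal. In case (2), let $\alpha$ be the root moving $D$. As $2\alpha\in X^*(P)$, it is orthogonal to the roots of the Levi subgroup of $P$. So $F\to F'$ is a locally trivial $\PP^1$-bundle. On its fibres $L_{\omega_D}$ has degree two and the other $L_{\omega_{D'}}$ are trivial, which gives the claim.
\end{proof}

Choose $\hat y_0\in\hat Y$ over a point $y_0$ of the dense $B$-orbit, and scale the $s_D$ so that $s_D(\hat y_0)=1$. The curve $x(t)=2\rho^\vee(t)\hat y_0$ extends to a section of $\fX\to\A^1$. Indeed, if $v\in V_k$ has weight $\eta$, then $t^jv$ takes the value $t^{j-\langle\eta,2\rho^\vee\rangle}v(\hat y_0)$ on it. Only highest weight vectors survive at $t=0$, so $x(0)=\pi(o,(1,\dots,1))$.

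\section{Shift operators and twisted periods}\label{sec:periods}
Let $X$ be $Y$ or $F$. Put $\mathsf P_Y=\Pic Y$ and $\mathsf P_F=X^*(P)$, both viewed as lattices of equivariant line bundles. If $\cF$ is a $G$-bundle on $\PP^1$, a section of the associated bundle $\cF(X)$ has a degree $d\in\Hom(\mathsf P_X,\Z)$. We write $q^d$ for the corresponding character of $\cK_X$.

For $\lambda\in\Lambda$, let $\cF_\lambda$ be induced from the $T$-bundle on which each character $\chi$ has degree $\langle\chi,\lambda\rangle$. We frame it at $\infty$. The rotation action of $\Cx$ on $\PP^1$ lifts to $\cF_\lambda$ so as to preserve the framing. Let $z$ be the weight of $T_0\PP^1$.

\begin{df}\label{df:period}
Let $\cM^X_{\lambda,d}$ be the stack of genus zero stable maps to $\cF_\lambda(X)$ in the section class of degree $d$ which have no vertical component over $\infty$ and pass through a given point over $\infty$. Its virtual dimension $e$ is the degree of the vertical tangent bundle. Define
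\[
\int_{[\cM^X_{\lambda,d}]^{\rm vir}}1=N^X_{\lambda,d}\,z^{-e},\qquad \Pi^\lambda_X=\sum_dN^X_{\lambda,d}\,q^dz^{-e}.
\]
\end{df}
The integral is defined by $\Cx$-localization. The fixed locus is proper, because the absence of a vertical component over $\infty$ is an open and closed condition on fixed stable maps. Such integrals are compatible with proper equivariant pushforward.

We relate these series to quantum cohomology. Let $\cA_X=H_T^\bullet(X)[z]\otimes\C[\cK_X]$. No completion is needed since $X$ is Fano, and $\cA_X/z=QH_T(X)$. For $\cL\in\mathsf P_X$, put $\nabla_\cL=z\partial_\cL+c_1^T(\cL)\star$, where $\partial_\cL q^d=d(\cL)q^d$. Givental's fundamental solution $M$ satisfies
\[
M\nabla_\cL=(z\partial_\cL+c_1^T(\cL))M,
\]
and $J=M1$ is the small $J$-function. The set $X^T$ is finite. By \cite[Theorem~3.14]{Ir}, the shift operators $\bS_\lambda$ on $\cA_X$ satisfy
\begin{equation}\label{eq:shift}
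(M\bS_\lambda\varphi)|_p(a)=q^{d_p(\lambda)}\prod_{\chi\in T_pX}[\chi]_{\langle\chi,\lambda\rangle}\cdot(M\varphi)|_p(a+z\lambda),\qquad p\in X^T,\ a\in\lt .
\end{equation}
Here $\chi$ runs over the tangent weights. We have normalized the Novikov variables by the degrees just defined, so $d_p(\lambda)$ is the degree of the constant section $p$.

The $\bS_\lambda$ give an action of $\Lambda$ commuting with $\nabla$, and $w\bS_\lambda w^{-1}=\bS_{w\lambda}$ for $w\in W$. Modulo $z$, the operator $\bS_\lambda$ is multiplication by the Seidel element $S_\lambda\in QH_T(X)$. The resulting map $\C[C_T]\to QH_T(X)$ extends to $H^T_\bullet(\mathrm{Gr}_G)$. Taking $W$-invariants gives the Seidel homomorphism $\C[C_G]\to QH_G(X)$ of \cite{GMP,CCL}, which defines the support of $QH_G(X)$ in $\cK_X\times C_G$.

The operators $q^d$, $\nabla_\cL$, $\bS_\lambda$ and $\chi\in\lt^*$ make $\cA_X$ a module over the algebra $\sD$ of $z$-differential operators on $\cK_X\times\check T$. Let $\ell_X(\varphi)$ be the $H^0(X)$-component of $M\varphi$ at $a=0$. Then $\ell_X$ is linear over $\C[z]\otimes\C[\cK_X]$, and
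\begin{equation}\label{eq:ell}
\ell_X(\nabla_\cL\varphi)=z\partial_\cL\ell_X(\varphi),\qquad \ell_X(\chi\varphi)=0\quad(\chi\in\lt^*).
\end{equation}

\begin{lem}\label{lem:ell}
We have $\Pi_X^\lambda=\ell_X(\bS_\lambda1)$.
\end{lem}
\begin{proof}
Drop the point condition in Definition~\ref{df:period}, and push the $T\times\Cx$-equivariant virtual classes forward by evaluation at $\infty$. The result is defined by $\Cx$-localization alone, so it can be specialized to $a=0$. Its restriction to any point of $X$ is then $\Pi_X^\lambda$.

Before specializing, restrict it to $p\in X^T$. A $T\times\Cx$-fixed map through $p$ is the constant section $p$ with a tree attached over $0$. The section contributes the factors $q^{d_p(\lambda)}\prod[\chi]_{\langle\chi,\lambda\rangle}$, and the trees contribute $J|_p(a+z\lambda)$. By \eqref{eq:shift}, the pushforward is $M\bS_\lambda1$.
\end{proof}

The following theorem is the geometric core of the paper. It is proved in the next section.

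\begin{thm}\label{thm:reduction}
For all $\lambda$ and $d$,
\[
N^Y_{\lambda,d}=\sum_\beta N^F_{\lambda,\beta}\prod_{D\in\Delta}\frac{c_D^{\,n_D}}{n_D!},\qquad n_D=d(D)-\beta(\omega_D).
\]
The sum runs over those $\beta\in\Hom(X^*(P),\Z)$ for which all $n_D\ge0$, and $0^0=1$.
\end{thm}

\begin{exmp}
Let $Y=\PP(\operatorname{Sym}^2\C^2)$ and $G=\mathrm{SL}_2$, so $F=\PP^1$. The set $\Delta$ consists of the invariant conic and a tangent line, which has type $2a$. The theorem gives the expected value
\[
N^Y_{0,d}=\frac1{(2d)!}\sum_{k+2\beta=d}\frac{2^k}{k!\,\beta!^2}=\frac1{d!^3}.
\]
\end{exmp}

\section{Proof of Theorem~\ref{thm:reduction}}
Fix $\lambda$ and $d$. By (S3), the weight $\kappa=2\rho_P-\sum m_D\omega_D$ is a character of $G$, and the virtual dimension is
\begin{equation}\label{eq:e}
e=\sum_Dm_D\,d(D)+\langle\kappa,\lambda\rangle .
\end{equation}

We first remove obstructions by letting the bundle vary. Let $w$ be a coordinate on $\PP^1$ vanishing at $\infty$. The space $H^1(\ad\cF_\lambda(-\infty))$ has a basis of \v Cech cocycles $w^{k_j}e_{\alpha_j}$, where the $e_{\alpha_j}$ are root vectors. Multiply the transition function of $\cF_\lambda$ by $\prod_j\exp(s_jw^{k_j}e_{\alpha_j})$. This gives a $\Cx$-equivariant family $\cF$ of framed bundles over an affine space. Let $S$ be the invariant open neighbourhood of the origin on which the Kodaira--Spencer map
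\[
T_sS\to H^1(\ad\cF_s(-\infty))
\]
is onto. Put $\nu=e+\dim S$.

A section with prescribed value at $\infty$ will be called \emph{based}.

\begin{lem}\label{lem:smooth}
Let $X$ be $Y$ or $F$, with a base point in the dense $G$-orbit. For every based section $u$ of $\cF_s(X)$ with normal bundle $N_u$, the map $T_sS\to H^1(N_u(-\infty))$ is onto. Hence the space of pairs $(s,u)$ is smooth of dimension $\dim S+\deg N_u$.
\end{lem}
\begin{proof}
The action map $\ad\cF_s\to N_u$ is generically surjective. After twisting by $\oh(-\infty)$, it is therefore surjective on $H^1$.
\end{proof}

Twist $\fX$ by $\cF$ and by the framed $K$-bundle of degree $d$. Let
\[
\cQ\longrightarrow S\times\A^1
\]
be the scheme of sections with value $x(t)$ at $\infty$. It is affine and of finite type over $S\times\A^1$. For $t\ne0$, a point of $\cQ_t$ is a multiplicative system of maps $\cF_s(H^0(Y,\cL))\to\oh(d(\cL))$. We call it a quasi-section.

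Let $\cQ^\circ\subset\cQ|_{t\ne0}$ be the open set of quasi-sections with values in $\hat Y$. These are the based sections of $\cF_s(Y)$ of degree $d$. By Lemma~\ref{lem:smooth}, $\cQ^\circ$ is smooth over $\Cx$ of relative dimension $\nu$. Let $\zeta$ be the cycle of its closure in $\cQ$, and let $\zeta_t$ be the intersection of $\zeta$ with the fibre over $t$.

Write $0^!$ for the Gysin map of $0\in S$. Over $s=0$, each weight vector in $\C[\fX]$ evaluates on a section to a polynomial in $w$, whose constant term is prescribed. Taking the remaining coefficients for a finite set of generators embeds $\cQ|_{s=0}$ as a closed subscheme of $V\times\A^1$, where $V$ is a $\Cx$-module with positive weights. An equivariant cycle on $V\times\A^1$ has the same class on all fibres, and Gysin maps commute. Thus
\begin{equation}\label{eq:specialize}
\int_{0^!\zeta_1}1=\int_{0^!\zeta_0}1 .
\end{equation}
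We now compute the two sides.

\begin{lem}\label{lem:general}
For $t\neq0$, we have $\dim(\cQ_t\setminus\cQ^\circ_t)<\nu$. Moreover, $\int_{0^!\zeta_1}1=N^Y_{\lambda,d}z^{-e}$.
\end{lem}
\begin{proof}
A quasi-section $\sigma$ lies in $\hat Y$ near $\infty$, so it determines a based section $u$ of $\cF_s(Y)$. Near each of the finitely many points $p$ where $\sigma$ leaves $\hat Y$, it equals $w_p^{\delta_p}\hat u$. Here $w_p$ is a local parameter, $\hat u$ is a local lift of $u$ to $\hat Y$, and $\delta_p\in\Hom(\Pic Y,\Z)$ is nonzero. The section $u$ has degree $d-\sum\delta_p$, and $\sigma$ is determined by $u$ and the pairs $(p,\delta_p)$.

Since $\sigma$ is regular, $\delta_p(\cL)\ge0$ whenever $\cL$ has a section that is nonzero at $u(p)$. Hence $\delta_p$ is nonnegative on the ample cone. As $-K_Y$ lies in its interior, $\delta_p(-K_Y)\ge1$.

Suppose that $u(p)$ lies in the dense $G$-orbit. Then $\delta_p(D)\ge0$ for all $D\in\Delta$. If $\sum m_D\delta_p(D)$ were $1$, the relation $\sum\delta_p(D)v_D=0$ would give $v_D=0$ for some $D$ with $m_D=1$. This is impossible, so $\delta_p(-K_Y)\ge2$.

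A given $u$ leaves the dense orbit at only finitely many points. So each $p$ either lowers the dimension of the space of pairs $(s,u)$ by at least two and adds one parameter, or lowers it by at least one and adds none. This proves the first claim. It follows that $\zeta_1$ is the cycle of the closure of $\cQ_1^\circ$.

Let $\cM\to S$ be the stack of stable maps to $\cF_s(Y)$ as in Definition~\ref{df:period}, based at $y_0$. Then $0^![\cM]^{\rm vir}=[\cM^Y_{\lambda,d}]^{\rm vir}$. It contains $\cQ_1^\circ$ as an unobstructed open substack, but it need not map to $\cQ_1$. We therefore compare the two in a third space. Fix a very ample $\cL$, and let $\mathbb V\to S$ be the scheme of based maps $\cF_s(H^0(\cL))\to\oh(d(\cL))$. Contraction of vertical components gives a proper morphism $\cM\to\mathbb V$ \cite{Gi96,PR}.

The projection $\cQ_1\to\mathbb V$ is also proper. Let $A$ be a discrete valuation ring, and let $\sigma$ be a quasi-section over its fraction field whose image in $\mathbb V$ extends over $A$. That image defines a section of $\cF(Y)$ on a neighbourhood $O\subset\PP^1_A$ of $\infty\times\Spec A$. After shrinking $O$, lift it to a based section $\hat u$ with values in $\hat Y$. On the generic fibre of $O$ we have $\sigma=k\hat u$ for a map $k$ to $K$. Each coordinate of $k$ is a unit on $O$ times a power of the uniformizer. The power is zero because $k(\infty)=1$. Hence $\sigma$ extends to $O$. It then extends to the regular surface $\PP^1_A$, since the target is affine and only finitely many closed points remain.

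Finally, the image of $\cM\setminus\cQ_1^\circ$ in $\mathbb V$ has dimension less than $\nu$. Indeed, the image of a stable map depends only on its section component $u$, the attaching points $p$ and the classes $\delta_p$ of the attached trees. We have $\delta_p(-K_Y)\geq1$. If $u(p)$ is in the dense orbit, the tree contains a free rational curve, so $\delta_p(-K_Y)\ge2$. The count above now applies. Thus $[\cM]^{\rm vir}$ and $\zeta_1$ have the same equivariant pushforward to $\mathbb V$, and the second claim follows.
\end{proof}

Now consider $t=0$. By Lemma~\ref{lem:contraction}, a point of $\cQ_0$ lifts uniquely to a based section with values in $E$. Such a section consists of a based section $u$ of $\cF_s(F)$, of some degree $\beta$, together with
\[
\varphi_D\in H^0(\oh(n_D)),\qquad \varphi_D(\infty)=1,\qquad n_D=d(D)-\beta(\omega_D)\ge0 .
\]
Let $\cQ_0^\beta\subset\cQ_0$ be the locus with given $\beta$. Since $\beta(\kappa)=\langle\kappa,\lambda\rangle$, Lemma~\ref{lem:smooth} and \eqref{eq:e} show that it has pure dimension
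\begin{equation}\label{eq:dim}
\dim S+\beta(2\rho_P)+\sum_Dn_D=\nu-\sum_D(m_D-1)n_D .
\end{equation}

\begin{lem}\label{lem:special}
We have $\zeta_0=\sum_\beta\bigl(\prod_Dc_D^{n_D}\bigr)\,[\overline{\cQ_0^\beta}]$.
\end{lem}
\begin{proof}
By \eqref{eq:dim}, $\cQ_0$ has dimension at most $\nu$. Its $\nu$-dimensional components come from those $\beta$ with $n_D=0$ for all $D$ of type $b$. Let $\sigma=\pi(u,(\varphi_D))$ be a general point of one of them, so that $\prod\varphi_D$ has simple zeros. Let $p_1,\dots,p_k$ be the zeros of those $\varphi_D$ with $D$ of type $2a$. We must show that the multiplicity of $\zeta_0$ at $\sigma$ is $2^k$. We work with analytic germs.

By flatness and Lemma~\ref{lem:contraction}, $\fX\to\A^1$ is smooth along $\sigma$ away from the $p_i$. Near $\sigma(p_i)$ it is a deformation of a transversal $A_1$-singularity. After trivializing the bundles, the Morse lemma with parameters puts it in the form
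\[
x_1^2-x_0x_2=t\,g(v,t),
\]
where $v$ denotes the remaining coordinates. The lift of $\sigma$ to $E$ is transverse to the exceptional divisor. So we may assume that $x_0\circ\sigma$ has a simple zero at $p_i$, and that the lift lies in the chart $(x_0,x_1/x_0,v)$ of $E$.

In any deformation of $\sigma$, the function $x_0$ has a unique zero $p_i'$ near $p_i$. The function $x_2$ is determined by $(x_0,x_1,v)$, and it is regular exactly when
\begin{equation}\label{eq:local}
x_1(p_i')^2=t\,g(v(p_i'),t).
\end{equation}
Over a small disc around each $p_i$, replace the target by the smooth space with coordinates $(x_0,x_1,v)$. Over the boundary annulus the two targets agree near $\sigma$, because $x_0\ne0$ there. So they glue to a family of manifolds that is smooth over $\PP^1\times S\times\A^1$. Let $\cQ'$ be its space of based sections near $\sigma$. Then $\cQ\subset\cQ'$ is cut out by the $k$ equations \eqref{eq:local}.

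Let $N$ be the normal bundle of the lift of $\sigma$ to $E$. It is an extension of $N_u$ by $\bigoplus\oh(n_D)$, so $T_sS\to H^1(N(-\infty))$ is onto. The normal bundle $N'$ in the modified target contains $N$ with colength $k$. Hence $T_sS\to H^1(N'(-\infty))$ is onto as well, and $\cQ'$ is smooth over $\A^1$ of relative dimension $\nu+k$.

Put $b_i=x_1(p_i')$, a function on $\cQ'$. The subspace $t=b_1=\dots=b_k=0$ is the space of based sections with values in $E$, which is smooth of dimension $\nu$. So $t,b_1,\dots,b_k$ are part of a coordinate system on $\cQ'$. By \eqref{eq:local},
\[
\cQ=\{b_i^2=t\,g_i,\ 1\le i\le k\}
\]
for some functions $g_i$. This is a complete intersection, flat over $\A^1$, whose special fibre has multiplicity $2^k$. Its components have dimension $\nu+1$, so by Lemma~\ref{lem:general} they all meet the reduced open set $\cQ^\circ$. Its fundamental cycle is therefore $\zeta$ near $\sigma$, and the lemma follows.
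\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\cM_\beta\to S$ be the stack of stable maps to $\cF_s(F)$ of degree $\beta$ as in Definition~\ref{df:period}, based at $o$. Since $F$ is homogeneous, the proof of Lemma~\ref{lem:smooth} applies to nodal curves too. So $\cM_\beta$ is unobstructed, the sections are dense in it, and $0^![\cM_\beta]=[\cM^F_{\lambda,\beta}]^{\rm vir}$.

Contract the vertical components using each $L_{\omega_D}$, and multiply by $\varphi_D$. This defines a proper morphism
\[
\cM_\beta\times\prod_D\A^{n_D}\longrightarrow\cQ_0 ,
\]
which is birational onto $\overline{\cQ_0^\beta}$. The weights on $\A^{n_D}$ are $z,2z,\dots,n_Dz$, so it contributes $1/(n_D!\,z^{n_D})$ to the integral. The theorem now follows from \eqref{eq:specialize} and Lemmas~\ref{lem:general} and \ref{lem:special}.
\end{proof}

\section{Periods of the mirror}
For $X=Y$ or $F$, let $\Omega^\bullet$ denote the regular forms on $X^\vee$ relative to $\cK_X$, with coefficients in $\C[\lt][z]$. The Brieskorn lattice is
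\[
\cB_X=\Omega^{\rm top}\big/\bigl(zd+df\wedge{}+\langle a,d\log\tau\rangle\wedge{}\bigr)\Omega^{\rm top-1}.
\]
The algebra $\sD$ acts on it by the Gauss--Manin connection and by $\bS_\lambda(g(a)\Omega)=\tau^\lambda g(a+z\lambda)\Omega$. Modulo $z$, it is the coordinate ring of the equivariant critical scheme. The functional
\[
\ell^\vee_X(g\Omega)=\oint g|_{a=0}\,e^{f/z}\,\Omega
\]
is well defined on $\cB_X$ and satisfies \eqref{eq:ell}.

We use the following known properties of Rietsch's mirror \cite{Ri}, which is a parabolic geometric crystal of \cite{BK}. The central torus of $G$ contributes only a trivial factor to them.
\begin{enumerate}
\item[(R1)] (See \cite{LT,Ch2}.) The variety $F^\vee$ has a dense open chart $\cK_F\times(\Cx)^n$ on which
\[
f_F=\sum_ju_j+\sum_\alpha q^{\alpha^\vee}P_\alpha(u),\qquad \tau_F=q\prod_j\gamma_j(u_j)^{-1},\qquad\Omega_F=\bigwedge_j\frac{du_j}{u_j}.
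\]
Here $\alpha$ runs over the simple roots among the $\gamma_j$, and the $P_\alpha$ are Laurent polynomials with positive coefficients. For positive $q$, the function $f_F$ has a critical point with all $u_j>0$. Consequently its exponents in $u$ positively span $\mathbb R^n$.
\item[(R2)] (Chow \cite{Ch1}.) There is an isomorphism $\Phi:\cB_F\to\cA_F$ with $\Phi[\Omega_F]=1$. It is linear over $\C[\lt][z]\otimes\C[\cK_F]$, intertwines the connections and the shift operators, and is a ring isomorphism modulo $z$.
\end{enumerate}
The form $\Omega$ on $Y^\vee$ is the product of $\Omega_F$ with the invariant volume form on the fibres of $(\Cx)^\Delta\to\cK_Y$.

\begin{lem}\label{lem:flag}
We have $\ell_F\circ\Phi=\ell_F^\vee$. In particular, $\Pi^\lambda_F=\oint e^{f_F/z}\tau_F^\lambda\,\Omega_F$.
\end{lem}
\begin{proof}
Define a functional on Laurent polynomials in $u$ by $h(u^{-k})=\prod_j[\gamma_j]_{k_j}$. Put
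\[
\hat h(g\Omega_F)=h\Bigl(g\exp\bigl(\textstyle\sum_\alpha q^{\alpha^\vee}P_\alpha/z\bigr)\Bigr),
\]
expanded in powers of $q$. The identity $[\chi]_{k-1}=(\chi+kz)[\chi]_k$ shows that $\hat h$ descends to $\cB_F$. We also have $\hat h\nabla_\mu=(z\partial_\mu+\mu)\hat h$ for $\mu\in X^*(P)$. Write $\hat h\Phi^{-1}M^{-1}=\sum_\beta q^\beta\psi_\beta$, where the $\psi_\beta$ are functionals on localized equivariant cohomology. Then
\[
\psi_\beta\circ c_1^T(L_\mu)=(\mu+z\beta(\mu))\,\psi_\beta .
\]
For ample $\mu$, the eigenvalues of $c_1^T(L_\mu)$ are the distinct Weyl conjugates of $\mu$. Hence $\psi_\beta=0$ for $\beta\neq0$, and $\psi_0$ is a multiple of restriction to $o$. Evaluating on $\Omega_F$ shows that the multiple is $1$. So $\hat h(\,\cdot\,)=(M\Phi\,\cdot\,)|_o$.

Now set $a=0$. Then $h(u^{-k})$ becomes the constant term of $u^{-k}\exp(\sum u_j/z)$, which proves the first claim. The second follows from Lemma~\ref{lem:ell}.
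\end{proof}

\begin{thm}\label{thm:period}
For every $\lambda\in\Lambda$, we have $\Pi_Y^\lambda=\oint e^{f/z}\tau^\lambda\Omega$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:flag}, integrating over the variables $u$ gives $\exp(\sum c_Dy_D/z)\,\Pi_F^\lambda(q_F(y))$. By (S1), the remaining integral keeps exactly the monomials $q^d=\prod y_D^{d(D)}$. The coefficient of $q^d$ is $z^{-e}$ times the sum in Theorem~\ref{thm:reduction}.
\end{proof}

\section{Nonabelian lifting and quantum cohomology}
Put $\cR=\C[Z]$. On $\cA'=H^\bullet_T(F)[z,y^{\pm1}]$ we use the quantum product at $q_F(y)$, and we define
\[
\xi_D=c_1^T(L_{\omega_D})+c_Dy_D,\qquad \delta_D=zy_D\partial_{y_D}+\xi_D\star .
\]
For $\chi\in\Xi$, put $\xi_\chi=\sum v_D(\chi)\xi_D$ and $\delta_\chi=\sum v_D(\chi)\delta_D$. Integrating first along $F^\vee$ and applying (R2), we obtain
\begin{equation}\label{eq:presentation}
\cB_Y=\cA'\Big/\sum_{\chi\in\Xi}\delta_\chi\cA',\qquad \cR=(\cA'/z)\big/(\xi_\chi:\chi\in\Xi).
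\end{equation}
The connection $\nabla_{\oh(D)}$ is induced by $\delta_D$, and the shift operators are induced by those of $F$. The group $W$ acts on $\cB_Y$ and $\cR$ through $H_T^\bullet(F)$. It acts trivially on $\cB_Y/\lt^*\cB_Y$, so $\ell_Y^\vee$ is $W$-invariant.

\begin{lem}\label{lem:newton}
On the dense torus of a fibre of $Y^\vee\to\cK_Y$, the exponents of $f$ generate the character lattice and positively span its real span.
\end{lem}
\begin{proof}
Let $\alpha$ be a simple root among the $\gamma_j$. The number $N^F_{0,\alpha^\vee}$ is positive, being the equivariant multiplicity of a nonempty cone in a vector space with positive weights. By Lemma~\ref{lem:flag}, $q_F^{\alpha^\vee}$ is therefore a product of monomials of $f_F$.

The character lattice is $\Xi^*\oplus\Z^n$. The monoid generated by the exponents contains each such $\alpha^\vee|_\Xi$, and it contains each $v_D$ with $c_D\neq0$. By (S2) it contains all the $v_D$. They generate $\Xi^*$ because $\Pic Y$ is torsion-free. They positively span because $Y$ has no nonconstant regular functions. The claim now follows from (R1).
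\end{proof}

Thus, for positive $q$ and real $a$, the function $f+\langle a,\log\tau\rangle$ is proper and strictly convex in logarithmic coordinates on the positive part of the fibre. Let $p(q,a)$ be its minimum point. These points show that $Z$ dominates $\cK_Y\times\lt$.

\begin{lem}\label{lem:structure}
The module $\cB_Y$ is free over $\C[z]$. The ring $\cR^W$ is a polynomial ring in $\dim T-r$ variables over $\C[y^{\pm1}]$, and
\begin{equation}\label{eq:nilHecke}
\cR=\C[\lt]\otimes_{\C[\lt]^W}\cR^W .
\end{equation}
The scheme $Z$ is reduced of dimension $\dim(\cK_Y\times\lt)$, and $W$ permutes its irreducible components transitively.
\end{lem}
\begin{proof}
Let $\chi_1,\dots,\chi_r$ be a basis of $\Xi$. The ring $H^\bullet_G(F)$ is a polynomial ring in $\dim T$ variables, and the $c_1^G(L_{\chi_i})$ can be taken among its generators. The module $H^\bullet_T(F)=\C[\lt]\otimes_{\C[\lt]^W}H^\bullet_G(F)$ is free over it.

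Filter $\cA'$ by cohomological degree, giving $z$ and $y$ degree zero. The commuting operators $\delta_{\chi_i}$ have leading terms $c_1^T(L_{\chi_i})\cup$. Hence $\cA'$ is free over $\C[z][\delta_{\chi_1},\dots,\delta_{\chi_r}]$, and $\cB_Y$ is free over $\C[z]$. In the same way, $(\cA'/z)^W$ is a polynomial ring over $\C[y^{\pm1}]$ with the $\xi_{\chi_i}$ among its generators. This gives the description of $\cR^W$, formula \eqref{eq:nilHecke} and the dimension of $Z$.

So $\cR$ is free over the domain $\cR^W$. It is generically \'etale over it, because $Z$ dominates $\lt$. The remaining claims follow.
\end{proof}

\begin{prop}\label{prop:faithful}
If $\omega\in\cB_Y$ satisfies $\ell^\vee_Y(\bS_\lambda\omega)=0$ for all $\lambda\in\Lambda$, then $\omega=0$.
\end{prop}
\begin{proof}
Let $\mathcal I$ be the set of such $\omega$. It is $W$-stable, and $z\omega\in\mathcal I$ implies $\omega\in\mathcal I$. Since $\cB_Y$ is free over $\C[z]$, it suffices to show that $\mathcal I\subset z\cB_Y$.

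Let $\omega=g(a,z)\Omega\in\mathcal I$. Fix a positive $q$ and $\lambda\in\Lambda$. Evaluating $\ell_Y^\vee(\bS_{k\lambda}\omega)$ at $z=1/k$ gives
\[
\oint g(\lambda,1/k)\,\bigl(e^f\tau^\lambda\bigr)^k\,\Omega=0\qquad(k\ge1).
\]
Translate the compact torus so that it passes through $p(q,\lambda)$. By positivity and Lemma~\ref{lem:newton}, this point is the unique maximum of $|e^f\tau^\lambda|$ on the torus. It is also a nondegenerate critical point of $e^f\tau^\lambda$. Letting $k\to\infty$, Laplace's method shows that $g|_{z=0}$ vanishes at $(p(q,\lambda),\lambda)\in Z$.

The pairs $(q,\lambda)$ are Zariski dense in $\cK_Y\times\lt$. So the closure of these points contains a component of $Z$, and all elements of $\mathcal I$ vanish on it. As $\mathcal I$ is $W$-stable, Lemma~\ref{lem:structure} shows that they vanish in $\cR=\cB_Y/z$.
\end{proof}

Let $QH'\subset QH_T(Y)$ be the subalgebra generated over $\C[\cK_Y\times\lt]$ by the divisor classes and the Seidel elements.

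\begin{thm}\label{thm:brane}
\begin{enumerate}
\item There is a $\sD$-linear map $\Theta:\sD\cdot1\to\cB_Y$ with $\Theta(1)=[\Omega]$.
\item There is a homomorphism of $\C[\cK_Y\times\lt]$-algebras $\theta:QH'\to\cR$ with $\theta(c_1^T(\oh(D)))=\xi_D$ and $\theta(S_\lambda)=\tau^\lambda$.
\item Part \textup{(2)} of Theorem~\ref{intro:brane} holds.
\end{enumerate}
\end{thm}
\begin{proof}
(1): Every element of $\sD$ is a sum of terms $\chi^iq^d\nabla^j\bS_\lambda$ with coefficients in $\C[z]$. So \eqref{eq:ell}, Lemma~\ref{lem:ell} and Theorem~\ref{thm:period} give
\[
\ell_Y(U\cdot1)=\ell^\vee_Y(U[\Omega])\qquad\text{for all }U\in\sD .
\]
If $U\cdot1=0$, apply this to $\bS_\lambda U$ for all $\lambda$. Proposition~\ref{prop:faithful} gives $U[\Omega]=0$.

(2): The algebra $\sD/z$ is commutative and maps onto $QH'$. Suppose $U\in\sD$ has image zero in $QH'$, so that $U\cA_Y\subset z\cA_Y$. Let $\mathcal N$ be the $z$-saturation of $\sD\cdot1$ in $\cA_Y$. Then $U\mathcal N\subset z\mathcal N$. Since $\cA_Y$ is a Noetherian $\C[\cK_Y\times\lt][z]$-module, $z^k\mathcal N\subset\sD\cdot1$ for some $k$. Hence $U^{k+1}\cdot1\in z\sD\cdot1$. Applying $\Theta$ shows that the image of $U$ in $\cR$ is nilpotent. It is zero because $\cR$ is reduced.

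(3): By \cite[Section~2]{CL}, formula \eqref{eq:nilHecke} says that $\cR$ is its own nil-Hecke closure, so the transverse Hilbert scheme of $Z$ is $Z/W$. It is smooth and irreducible by Lemma~\ref{lem:structure}. By \eqref{eq:presentation}, the Seidel homomorphism of $F$ gives a map $Z/W\to C_G$ compatible with $(\tau,a)$.

Over regular $a$, the space $C_G$ is $C_T/W$. So (2) shows that $Z/W$ maps into the support of $QH_G(Y)$. This support is finite over $\cK_Y\times\lt/W$, which $Z/W$ dominates. Hence the image of $Z/W$ is dense in a component.
\end{proof}

Recall that $Y$ is \emph{toroidal} if no color contains a $G$-orbit.

\begin{thm}\label{thm:toroidal}
Suppose that $Y$ is toroidal and that every $T$-fixed point lies on a closed $G$-orbit. Then $\Theta$ is injective, and $\theta$ induces a $W$-equivariant isomorphism $QH_T(Y)\otimes\bK\cong\cR\otimes\bK$.
\end{thm}
\begin{proof}
Fix an ample $\cL$. Let $O$ be a closed orbit, and let $\Sigma\subset\Delta$ be the set of divisors containing it. By \cite[Sections~17 and 29]{Ti}, we have $O\cong F$, the $v_D$ with $D\in\Sigma$ form a basis of $\Xi^*$, and $\cL=\sum_{D\notin\Sigma}k_DD$ with all $k_D>0$. Let $(\chi_D)_{D\in\Sigma}$ be the dual basis of $\Xi$.

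The classes of the $D\notin\Sigma$ form a basis of $\Pic Y$, and they give coordinates $q_D$ on $\cK_Y$. For $D\notin\Sigma$, the function $y_D$ is $q_D$ times a monomial in $(y_{D'})_{D'\in\Sigma}$. So the equations \eqref{eq:presentation} of $Z$ extend to the locus where all $q_D=0$. There the product on $F$ is classical, and the equations read
\[
y_D=-c_1^T(L_{\chi_D})\qquad(D\in\Sigma).
\]
For generic $a$ there is one simple solution for each $p\in O^T$, and these solutions persist for small $q_D$. On the solution attached to $p$, the function $\theta(c_1^T(\cL))$ tends to $c_1^T(\cL)|_p$.

If we multiply $q$ by $\cL\otimes\epsilon$ and let $\epsilon\to0$, the $q_D$ become small for all closed orbits at once. The weights $\cL|_p$ are pairwise distinct. On a single orbit this holds because $\cL$ is ample. Different closed orbits correspond to different $B$-eigensections of $\cL$, and so to different dominant weights.

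It follows that the minimal polynomial of $\theta(c_1^T(\cL))$ over $\bK$ has degree at least $|Y^T|=\dim H^\bullet(Y)$. Hence $c_1^T(\cL)$ generates $QH_T(Y)\otimes\bK$, and $\theta\otimes\bK$ is injective and $W$-equivariant. The elements $\nabla_\cL^i[\Omega]$ with $0\le i<|Y^T|$ are independent modulo $z$, hence independent over $\C[\cK_Y\times\lt][z]$. So the kernel of $\Theta$ is a torsion submodule of $\cA_Y$, and it vanishes.

It remains to prove surjectivity. The image of $\theta\otimes\bK$ is a subalgebra of a finite-dimensional algebra, so it is closed under inverses. For $D\in\Sigma$ it contains $y_D=\xi_D-\omega_D$. Hence it contains all $y_D^{\pm1}$, and then all $c_1^T(L_{\omega_D})$. The sum of the latter classes generates $\cA'/z$ over $\C[\lt][y^{\pm1}]$ once the discriminant of its characteristic polynomial is inverted. This discriminant is nonzero on the solutions found above. It lies in the domain $\cR^W$, so it is invertible in $\cR\otimes\bK$.
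\end{proof}

\begin{exmp}\label{ex:quadric}
Let $Y$ be the four-dimensional quadric with the action of $\mathrm{Spin}_5$. Then $F$ is the three-dimensional quadric, and $\Delta$ consists of an invariant hyperplane section and a color of type $b$. By \eqref{eq:presentation}, $\cR\otimes\bK$ is defined by $(h^2-a_1^2)(h^2-a_2^2)=4q$, where $h$ is the hyperplane class. It has dimension $4$, whereas $\dim H^\bullet(Y)=6$. The two remaining $T$-fixed points lie in the dense orbit.
\end{exmp}

\section{Wonderful compactifications}
Let $H$ be semisimple of adjoint type, with simple roots $\alpha_i$, fundamental weights $\omega_i$ and fundamental coweights $\omega_i^\vee$. Let $T_H\subset B_H$ be a maximal torus and a Borel subgroup. We write $x$ for a point of the dual torus $\check T_H$, whose characters are the coweights.

Take $x^{\alpha_i^\vee}$ as the Novikov variables of $H/B_H^-$. The equivariant quantum cohomology ring $QH_H(H/B_H^-)$ then becomes $\C[T^*\check T_H]$, with momenta $\langle\mu,p\rangle=c_1^H(L_\mu)$. The equivariant parameters are the Toda Hamiltonians $\varpi(x,p)$ \cite{Kim}.

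We use the Peterson isomorphism \cite{LS}, in the form given for adjoint groups in \cite{CCL}. It says that the Seidel homomorphism identifies $\C[C_H]$ with a subring of $\C[T^*\check T_H]$ that has the same field of fractions and contains the elements
\[
\vartheta_j=x^{-\omega_j^\vee}.
\]
This subring is normal \cite{BFM}. It is also a Poisson subalgebra. Indeed, the quantum connection of $H/B_H^-$ is a free module of rank one over the $z$-differential operators on $\check T_H$. The quantized Coulomb branch algebra acts by endomorphisms of this module \cite{GMP,CCL}, and hence by right multiplication.

For $b\in(\Cx)^r$, put $w_b=\sum b_j\vartheta_j$. The derivation $\{w_b,\cdot\}$ lowers the degree in $p$, so it is locally nilpotent. Its exponential therefore preserves $\C[C_H]$. We choose the sign of the bracket so that this automorphism is
\[
\phi_b(x,p)=(x,\,p+dw_b(x)).
\]

\begin{thm}\label{thm:wonderful}
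After the base change $q=\prod_j[E_j]\otimes b_j$, there is an isomorphism of $\C[b^{\pm1}]$-algebras
\[
QH_{H\times H}(\overline H)\cong\C[C_H][b^{\pm1}].
\]
It sends $[E_j]$ to $b_j\vartheta_j$, and it sends the two copies of $H^\bullet_H(\mathrm{pt})$ onto the functions of $\varpi$ and of $\varpi\circ\phi_b$.
\end{thm}
\begin{proof}
Let $G$ be the universal cover of $H\times H$, with the Borel subgroup lying over $B_H\times B_H^-$. We recall some facts from \cite[Chapter~6]{BKu}. The variety $Y=\overline H$ is Fano and toroidal. Its $T$-fixed points lie on the closed orbit $F=H/B_H^-\times H/B_H$. The colors $D_i$ have type $b$ and weights $(\omega_i,-\omega_i)$, and $E_j\sim\sum_i\langle\alpha_j,\alpha_i^\vee\rangle D_i$.

After the base change, $(\Cx)^\Delta$ has coordinates $(b,x)$ given by
\[
y_{E_j}=b_jx^{-\omega_j^\vee},\qquad y_{D_i}=x^{\alpha_i^\vee}.
\]
Thus $\sum c_Dy_D=w_b$. Identify the two factors of $F$ by a Chevalley involution, and let $p$ and $p'$ be their momenta. The equations \eqref{eq:presentation} become $p+p'+dw_b=0$. Therefore
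\[
\cR^W=\C[T^*\check T_H][b^{\pm1}].
\]
The left equivariant parameters are $\varpi(x,p)$, and the right ones are $\varpi(x,-p-dw_b)$. Each Toda Hamiltonian is homogeneous when $\deg p=1$ and $\deg x^{\alpha_i^\vee}=2$, so it is even or odd in $p$. Hence the right parameters are, up to signs, the components of $\varpi\circ\phi_b$. In particular, all the equivariant parameters lie in $\C[C_H][b^{\pm1}]$.

By Theorem~\ref{thm:toroidal}, $\theta$ embeds $QH_{H\times H}(Y)$ in the field of fractions of $\C[C_H][b^{\pm1}]$, and $\theta[E_j]=y_{E_j}=b_j\vartheta_j$. The ring $QH_{H\times H}(Y)$ is integral over the ring generated by $b^{\pm1}$ and the equivariant parameters. By normality,
\begin{equation}\label{eq:inclusion}
QH_{H\times H}(Y)\subset\C[C_H][b^{\pm1}].
\end{equation}

To prove equality, extend the left equivariant parameters from $H$ to $T_H$. Then \eqref{eq:inclusion} becomes an inclusion of $QH_{T_H\times H}(Y)$ into the domain $H^{T_H}_\bullet(\mathrm{Gr}_H)[b^{\pm1}]$. Its image is stable under the divided difference operators.

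Let $\lambda$ be a coweight of the left factor. Its Seidel element $S_\lambda$ lies in $QH_{T_H\times H}(Y)$, because the base change supplies the required fractional powers of $q$. Choose $k\ge1$ such that $k\lambda$ is in the coroot lattice. By Theorem~\ref{thm:brane}(2), $S_\lambda^k$ is the class of the point $t^{k\lambda}\in\mathrm{Gr}_H$. So $S_\lambda$ is the class of $t^\lambda$ times a root of unity.

The image therefore contains $\C[C_{T_H}]$, and hence its nil-Hecke closure. For a group with no direct factor $\mathrm{Sp}_{2m}$, this closure is all of $H^{T_H}_\bullet(\mathrm{Gr}_H)$ by \cite[Section~4]{CL}. An adjoint group has no such factor, so \eqref{eq:inclusion} is an equality.
\end{proof}

Setting the equivariant parameters to zero gives the last statement of Theorem~\ref{intro:wonderful}.

\begin{exmp}
For $H=\mathrm{PGL}_2$ we have $\overline H=\PP^3$. The Coulomb branch is the surface $u^2-\varpi\vartheta^2=1$, and
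\[
\varpi\circ\phi_b=\varpi-bu+\tfrac14b^2\vartheta^2 .
\]
The hyperplane class is $h=b\vartheta/2$, and $q=b^2$. On $\varpi=\varpi\circ\phi_b=0$ we find $u=\pm1$ and $h^2=bu$. This is the familiar relation $h^4=q$.
\end{exmp}

\end{document}
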